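# Skein modules away from roots of unity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Kauffman bracket skein module of a closed oriented 3-manifold has the same dimension at every complex parameter that is not a root of unity. The same holds for each homology group of the derived tensor product attached to a punctured Heegaard splitting. The proof rests on a derived equivalence between topological modules over quantum tori with parameters $e^{2\pi i\tau}$ and $e^{-2\pi i/\tau}$, which trades an algebraic parameter for a transcendental one.

## 1 Introduction

### 1.1 Skein modules

Let $M$ be a closed connected oriented 3-manifold, and let $\mathrm{Sk}_A(M)$ be its Kauffman bracket skein module at $A\in\mathbb C^\times$. For transcendental $A$, its dimension equals the dimension $d(M)$ of the skein module over the field of rational functions. Gunningham–Jordan–Safronov [GJS23] proved that $d(M)$ is finite. At a root of unity the dimension can be infinite. The remaining parameters are algebraic numbers such as $2$ or $(3+4i)/5$, and for them the following has been expected.

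**Conjecture 1.1.** If $A$ is not a root of unity, then $\dim\mathrm{Sk}_A(M)=d(M)$.

The closest earlier result is due to Belletti [Bel26]. He gives an upper bound for the dimension which does not depend on $A$, and notes that this leaves open whether the dimension itself depends on $A$. We prove Conjecture 1.1 for every $M$.

### 1.2 Why a derived argument?

A finiteness theorem cannot prevent a presentation matrix from dropping rank at a special value of $A$. To rule this out we compare different values of $A$ directly.

Our statement about higher Tor groups is modelled on Bai's approach to derived skein theory [Bai26, Section 4], which builds on [GJS23]. One removes a ball from $M$ and keeps the whole derived tensor product of the two handlebody modules over an algebra attached to the punctured Heegaard surface. We do this with Muller's skein algebra [Mul16], which localizes to quantum tori. We then change the parameter by a second derived tensor product, with a bimodule over two different quantum tori. On the modules of interest the underived version of this second product is zero, and all the information lies in one higher Tor group. We do not use the axioms of [Bai26].

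### 1.3 This paper: a modular transform

We prove the following.

- **Independence of the parameter.** (Theorem 5.5) Conjecture 1.1 holds. The dimensions of the higher Tor groups of a punctured Heegaard splitting are also independent of $A$.
- **Cyclotomic torsion.** (Corollary 5.6) If the skein module over $\mathbb Q[A^{\pm1}]$ is a direct sum of cyclic modules, then all of its torsion is cyclotomic.
- **Modular transform.** (Theorems 3.2 and 3.8) In every rank, the substitution $\tau\mapsto-1/\tau$ induces an equivalence of abelian categories of hypergeometric modules over quantum tori.

The bimodule is Faddeev's modular double [Fad95], a complexified form of the Heisenberg bimodules of Connes and Rieffel [Rie88]. Intertwining a mutation and its dual by one quantum dilogarithm is a basic idea of quantum Teichmüller theory; see Fock–Goncharov [FG09]. The expectation that holonomic $q$-difference modules have a modular symmetry appears in Kontsevich–Soibelman's Riemann–Hilbert program and in Garoufalidis–Wheeler [GW22]. What we add is a proof that the algebraic transform is invertible and exact, and a formula for skein modules to which it applies.

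### 1.4 Outlook

1. Our theorem concerns the fibers of the skein module. Without a hypothesis such as that of Corollary 5.6, it does not determine the torsion submodule.
2. The transform replaces a lattice by its dual, which suggests a relation with Langlands duality. We do not identify the dual side with a skein module.

### 1.5 Notations

- Put $\mathbf e(x)=e^{2\pi ix}$. We fix $\tau\in\mathbb C\setminus\mathbb Q$ and write $A^r=\mathbf e(r\tau)$ for $r\in\mathbb Q$.
- A *rational scalar* is a number $\mathbf e(\alpha+\alpha'\tau)$ with $\alpha,\alpha'\in\mathbb Q$.
- The symbol $\doteq$ means equality up to a nonzero scalar.
- A module is *small* if its dimension over $\mathbb C$ is at most countable.
- Let $R\subset R'$ be subrings of a skew field. We call $R'$ a *localization* of $R$ if each element of $R'$ is both a left and a right fraction of elements of $R$, with denominator invertible in $R'$. This is an Ore localization, so it is flat on both sides. The relation is transitive. Two localizations of $R$ satisfy $R'\otimes^{\mathbb L}_RR''=R'R''$.

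### 1.6 Outline

Section 2 sets up the categories, and Section 3 constructs the modular transform. Section 4 describes a handlebody by a quantum Weyl algebra. Section 5 combines the two.

## 2 Categorical setting

### 2.1 Quantum tori and hypergeometric modules

Let $\Lambda$ be a lattice of rank $2n$ with a nondegenerate alternating $\mathbb Q$-valued form $\omega$. Put $\Lambda^\vee=\{u\in\Lambda\otimes\mathbb Q:\omega(u,\Lambda)\subset\mathbb Z\}$. The quantum torus $\mathcal T=\mathcal T_\tau(\Lambda)$ has basis $X^u$, $u\in\Lambda$, with
$$X^uX^v=A^{\omega(u,v)/2}X^{u+v}.$$
It is a simple Noetherian domain [MP88]. Its global dimension is the largest rank of a sublattice spanning a commutative subalgebra [Bro00], which is $n$.

**Definition 2.1.** Let $L\subset\Lambda$ be a primitive isotropic sublattice of rank $n$, and let $\alpha,\alpha'\in\mathrm{Hom}(L,\mathbb Q)$. The *delta module* $\delta(L,\alpha,\alpha')$ is induced from the character $X^l\mapsto\mathbf e(\alpha(l)+\alpha'(l)\tau)$ of $\mathbb C[L]$.

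**Definition 2.2.** A *mutation datum* is a tuple $(v,v^\vee,\alpha,\alpha',\varepsilon)$. Here $0\ne v\in\Lambda$, $v^\vee\in\Lambda^\vee$, $v=\rho v^\vee$ with $\rho>0$, $\alpha,\alpha'\in\mathbb Q$, and $\varepsilon=\pm1$. Put $Q=A^\rho$ and $Y=\mathbf e(\alpha)A^{\rho\alpha'}X^v$. The *mutation* is the automorphism of $\mathrm{Frac}\,\mathcal T$ given by
$$\mu(X^u)=X^u\,(Y;Q)_k^{\varepsilon},\qquad k=\omega(v^\vee,u).$$
Here $(Y;Q)_0=1$ and $(Y;Q)_{k+1}=(Y;Q)_k(1-Q^kY)$ for all $k\in\mathbb Z$.

Changing $\varepsilon$ inverts $\mu$. Every mutation that we meet later arises as follows. Suppose that $\omega(v,\Lambda)=4\mathbb Z$ and $\omega(v,u)=\pm4$. Fix the monomials commuting with $X^v$, and multiply $X^u$ on either side by $(1-cX^v)^{\pm1}$, where $c$ is a rational scalar. This is a mutation with $v^\vee=v/4$, both of $\mathcal T$ and of its opposite algebra.

Let $P$ be the $\mathbb C[Y^{\pm1}]$-span of the functions $(Y;Q)_k^{-\varepsilon}$. It consists of the rational functions whose poles in $\mathbb C^\times$ are simple and lie at points $Y=Q^{-j}$, with $j\ge0$ if $\varepsilon=1$ and $j<0$ if $\varepsilon=-1$. Set
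$$\mathbb P=\mu(\mathcal T)\mathcal T=P\mathcal T=\mu(\mathcal T)P,\qquad \mu_*N=\mathbb P\otimes_{\mathcal T}N,$$
where $\mathcal T$ acts on the left of $\mathbb P$ through $\mu$. On each side $\mathbb P$ is an increasing union of free modules of rank one, so it is flat.

**Definition 2.3.** Let $\mathbf v$ be a finite set of nonzero, pairwise orthogonal vectors in $\Lambda$. The nonzero polynomials in the individual $X^v$, $v\in\mathbf v$, generate an Ore set $S_{\mathbf v}$. A module $N$ is *$\mathbf v$-torsion* if $S_{\mathbf v}^{-1}N=0$. If $N$ has a smallest submodule with $\mathbf v$-torsion quotient, we denote this submodule by $N^{\mathbf v}$.

These notions depend only on the lines $\mathbb Qv$, so they also make sense for $\Lambda^\vee$.

**Definition 2.4.** The category $\mathrm{Hyp}_\tau(\Lambda)$ of *hypergeometric modules* is the smallest full subcategory of $\mathcal T$-modules that contains the delta modules and is closed under isomorphisms, finite sums, kernels, cokernels, the functors $\mu_*$, and $N\mapsto N^{\mathbf v}$ whenever this is defined.

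### 2.2 Derived categories

A DFN space is the strong dual of a nuclear Fréchet space. We use the following standard facts [Gro55].

- The completed tensor product $\widehat\otimes$ of two DFN spaces is DFN.
- Tensoring with a DFN space preserves acyclic complexes of DFN spaces.
- A small vector space $N$, with its finest locally convex topology, is DFN. Every linear map out of $N$ is continuous, and $Z\widehat\otimes N=Z\otimes N$ for every DFN space $Z$.

Let $\mathsf D(\mathcal T)$ be the homotopy category of bounded complexes of DFN $\mathcal T$-modules and continuous maps, with quasi-isomorphisms inverted. Cohomology is taken algebraically.

**Lemma 2.5.** *If $N$ is small and $H^i(Z)=0$ for $i<0$, then*
$$\mathrm{Hom}_{\mathsf D(\mathcal T)}(N,Z)=\mathrm{Hom}_{\mathcal T}(N,H^0Z).$$

*Proof.* Choose a finite resolution of $N$ by small projective modules. All maps and homotopies out of it are continuous. Hence it has no nonzero homotopy classes of maps to acyclic complexes, and it computes the same Hom groups as in the algebraic derived category. ∎

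## 3 The modular transform

In this section $\operatorname{Re}\tau>0$. Choose $b=\sqrt\tau$ with $\operatorname{Re}b>0$. Put $\tilde\tau=-1/\tau$ and $\tilde{\mathcal T}=\mathcal T_{\tilde\tau}(\Lambda^\vee)$.

### 3.1 An invertible bimodule

Let $\mathcal S_r$ be the Fréchet space of holomorphic functions on the tube $|\operatorname{Im}x_j|<r$ in $\mathbb C^n$ that decay faster than every exponential on each smaller closed tube. Put $\mathcal S=\bigcap_r\mathcal S_r$. Convolution with Gaussians shows that $\mathcal S$ is dense in each $\mathcal S_r$. Its dual is therefore
$$\mathcal E=\mathcal E(\mathbb R^n)=\bigcup_r\mathcal S_r'.$$
The Gelfand–Shilov space $\mathcal S$ is nuclear, and $\mathcal E(\mathbb R^{n+n'})=\mathcal E(\mathbb R^n)\widehat\otimes\mathcal E(\mathbb R^{n'})$ [DNV21].

Let $\mathcal R_r$ be the ring of holomorphic functions on the strip $|\operatorname{Im}x|<r$ with at most exponential growth on each smaller closed strip. It acts on $\mathcal S_r$ and $\mathcal S_r'$ through the first variable.

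**Lemma 3.1.** *Let $\operatorname{Re}\lambda\ne0$ and $c_1,\dots,c_l\ne0$. The Koszul complex of the operators $e^{\lambda x_j}-c_j$, $j\le l$, on $\mathcal E(\mathbb R^n)$ has homology only in degree $l$. This homology is the span of the evaluations at the common zeros in $\mathbb C^l$, tensored with $\mathcal E(\mathbb R^{n-l})$.*

*Proof.* By exactness of $\widehat\otimes$, we may take $n=l=1$. On a strip, $e^{\lambda x}-c$ is a unit of $\mathcal R_r$ times a polynomial with simple roots. It therefore maps $\mathcal S_r$ isomorphically onto the closed subspace of functions vanishing at those roots. Dualize and take the union over $r$. ∎

Choose coordinates $(a,p)$ on $\Lambda\otimes\mathbb R$ in which $\omega((a,p),(a',p'))=pa'-p'a$. For complex $(a,p)$, define an operator on $\mathcal S$ and $\mathcal E$ by
$$W(a,p)f(x)=\mathbf e(px-pa/2)f(x-a).$$
Then $W(y)W(y')=\mathbf e(\omega(y,y')/2)W(y+y')$. Consequently
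$$f\cdot X^u=W(ibu)f,\qquad \tilde X^{u'}\cdot f=W(iu'/b)f$$
make $\mathcal E$ a $(\tilde{\mathcal T},\mathcal T)$-bimodule.

We may change the symplectic coordinates freely. Such changes are implemented by linear substitutions, partial Fourier transforms and multiplication by $\mathbf e(\text{real quadratic form})$, all of which preserve $\mathcal S$.

The transposed operators $W(a,p)^t=W(-a,p)$ define a $(\mathcal T,\tilde{\mathcal T})$-bimodule $\mathcal E^t$. This is the same construction for $(\Lambda^\vee,-\omega,1/b)$, so each statement below has a counterpart for $\mathcal E^t$.

Fix a basis $u_1,\dots,u_{2n}$ of $\Lambda$. Write $\mathcal E\widehat\otimes^{\mathbb L}_{\mathcal T}Z$ for the Koszul complex, in degrees $-2n,\dots,0$, of the commuting operators
$$f\otimes z\longmapsto fX^{-u_j}\otimes X^{u_j}z-f\otimes z$$
on $\mathcal E\widehat\otimes Z$. Define
$$F=\mathcal E\widehat\otimes^{\mathbb L}_{\mathcal T}(-)[-n],\qquad G=\mathcal E^t\widehat\otimes^{\mathbb L}_{\tilde{\mathcal T}}(-)[-n].$$
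For small $N$ the Koszul complex computes ordinary Tor. Since the global dimension is $n$,
$$H^i(FN)=\mathrm{Tor}^{\mathcal T}_{n-i}(\mathcal E,N),\qquad H^i(FN)=0\ \text{ for } i<0. \tag{3.1}$$

**Theorem 3.2.** *The functors $F$ and $G$ are inverse equivalences between $\mathsf D(\mathcal T)$ and $\mathsf D(\tilde{\mathcal T})$.*

*Proof.* Regard $\mathcal E\widehat\otimes\mathcal E^t=\mathcal E(\mathbb R^{2n})$ as the space of kernels of operators $\mathcal S\to\mathcal E$. The kernel of $W(a,p)$ is the functional
$$\varphi\longmapsto\hat\varphi(a,p)=\int\mathbf e(ps)\,\varphi(s+a/2,s-a/2)\,ds.$$
The map $\varphi\mapsto\hat\varphi$ is an automorphism of $\mathcal S(\mathbb R^{2n})$. Under it, $W(y)$ becomes evaluation at $y$, and conjugation by $W(-ibu)$ becomes multiplication by $e^{2\pi b\,\omega(u,y)}$.

The common zeros of the functions $e^{2\pi b\,\omega(u_j,y)}-1$ form the lattice $(i/b)\Lambda^\vee$. By Lemma 3.1, the inclusion of the operators $W(iu'/b)$ is a continuous quasi-isomorphism of bimodules
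$$\tilde{\mathcal T}[2n]\longrightarrow\mathcal E\widehat\otimes^{\mathbb L}_{\mathcal T}\mathcal E^t.$$
Tensoring gives natural quasi-isomorphisms $FGZ\leftarrow\tilde{\mathcal T}\widehat\otimes^{\mathbb L}_{\tilde{\mathcal T}}Z\to Z$. The argument for $GF$ is symmetric. ∎

### 3.2 Good modules

**Definition 3.3.** A small module $N$ is *good* if $FN$ has cohomology only in degree zero and $\tilde N=H^0FN$ is small. Good $\tilde{\mathcal T}$-modules are defined using $G$.

By Lemma 2.5 and Theorem 3.2, $N\mapsto\tilde N$ is an equivalence between the two categories of good modules.

**Proposition 3.4.** *The module $\delta(L,\alpha,\alpha')$ is good. Its transform is $\delta(\Lambda^\vee\cap\mathbb QL,\alpha',-\alpha)$.*

*Proof.* Choose coordinates in which a basis of $L$ acts on $\mathcal E$ by the functions $e^{2\pi bx_j}$. The Tor groups in (3.1) can be computed over $\mathbb C[L]$. By Lemma 3.1 only $\mathrm{Tor}_n$ survives. Its basis consists of the evaluations at
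$$x\in i(\alpha+\mathbb Z^n)/b+i\alpha'b.$$
The group $\Lambda^\vee/(\Lambda^\vee\cap\mathbb QL)=\mathrm{Hom}(L,\mathbb Z)$ permutes these points simply transitively. For $l\in\Lambda^\vee\cap\mathbb QL$, the eigenvalue of $\tilde X^l$ at $i\alpha/b+i\alpha'b$ is $\mathbf e(\alpha'(l)-\alpha(l)\tilde\tau)$. ∎

**Proposition 3.5.** *Let $\mu$ have datum $(v,v^\vee,\alpha,\alpha',\varepsilon)$, and let $\tilde\mu$ be the mutation of $\tilde{\mathcal T}$ with datum $(v^\vee,v,\alpha',1-\alpha,\varepsilon)$. If $N$ is good, then $\mu_*N$ is good, with transform $\tilde\mu_*\tilde N$.*

*Proof.* By flatness and (3.1), it suffices to give a bimodule isomorphism $\mathcal E\otimes_{\mathcal T}\mathbb P\cong\tilde{\mathbb P}\otimes_{\tilde{\mathcal T}}\mathcal E$.

Choose coordinates with $v=(0,-\sqrt\rho\,e_1)$. Put $h=b\sqrt\rho$ and $y=x_1+i\alpha/h+i\alpha'h$. Then $Q=\mathbf e(h^2)$ and $\tilde Q=\mathbf e(-h^{-2})$. The elements $Y$ and $\tilde Y$ act by $e^{2\pi hy}$ and $\tilde Qe^{2\pi y/h}$.

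Let $k=\omega(v^\vee,u)$ and $k'=\omega(v,u')$. Conjugation by $W(ibu)$ shifts $y$ by $ikh$, and conjugation by $W(iu'/b)$ shifts $y$ by $ik'/h$. The two bimodules are as follows.

| Space | Action of $X^u$ | Action of $\tilde X^{u'}$ |
|---|---|---|
| $P\otimes_{\mathbb C[Y^{\pm1}]}\mathcal E$ | $(Y;Q)_k^{-\varepsilon}\,W(ibu)$ | $W(iu'/b)$ |
| $\tilde P\otimes_{\mathbb C[\tilde Y^{\pm1}]}\mathcal E$ | $W(ibu)$ | $W(iu'/b)\,(\tilde Y;\tilde Q)_{k'}^{\varepsilon}$ |

Let $\Phi(y)=\Phi_h(y-i(h+h^{-1})/2)$, where $\Phi_h$ is Faddeev's quantum dilogarithm. For $\operatorname{Re}h>0$ it has the following properties [FKV01, Appendix].

- It is meromorphic, with $\Phi(y+ih)=(1-Y)^{-1}\Phi(y)$ and $\Phi(y-i/h)=(1-\tilde Y)\Phi(y)$.
- Its zeros are the points $y_{j,l}=-ijh-il/h$ with $j,l\ge0$. Its poles are those with $j,l<0$. They are simple because $h^2\notin\mathbb Q$.
- In a horizontal strip, $\Phi_h(z)$ tends to $1$ at the left end and is asymptotic to a nonzero constant times $e^{\pi iz^2}$ at the right end.

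Thus, on each strip, $\Phi$ is a rational function times a unit of $\mathcal R_r$. Its divisor is
$$\sum_{j\ge0}y_{j,l}-\sum_{l<0}y_{j,l}=\sum_{l\ge0}y_{j,l}-\sum_{j<0}y_{j,l}.$$
For $\varepsilon=1$, the module $P$ allows poles where $j\ge0$, and $\tilde P$ allows poles where $l<0$. For $\varepsilon=-1$, they allow poles where $j<0$ and $l\ge0$, respectively. In both cases
$$\Phi^\varepsilon\,\mathcal R_rP=\mathcal R_r\tilde P.$$
Tensor this equality over $\mathcal R_r$ with $\mathcal S_r'$ and take the colimit in $r$. Multiplication by $\Phi^\varepsilon$ becomes a bijection between the two spaces in the table. The functional equations of $\Phi$ say that it intertwines both actions. ∎

**Lemma 3.6.** *If $N$ is small and $\mathbf v$-torsion, then every $H^i(FN)$ is $\mathbf v$-torsion.*

*Proof.* Let $\tilde S_{\mathbf v}$ be the corresponding Ore set in $\tilde{\mathcal T}$. For $v\in\mathbf v$ and $c\ne0$, Lemma 3.1 shows that $X^v-c$ is surjective on $\mathcal E$ with $\tilde S_{\mathbf v}$-torsion kernel. So $S_{\mathbf v}$ acts bijectively on $\tilde S_{\mathbf v}^{-1}\mathcal E$. Hence
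$$\tilde S_{\mathbf v}^{-1}\mathrm{Tor}^{\mathcal T}(\mathcal E,N)=\mathrm{Tor}^{S_{\mathbf v}^{-1}\mathcal T}(\tilde S_{\mathbf v}^{-1}\mathcal E,S_{\mathbf v}^{-1}N)=0.\qquad∎$$

The next lemma lets us pass to submodules and quotients without further analysis.

**Lemma 3.7.** *Let $N$ be good, and let $N\to V$ and $\tilde N\to V'$ be surjections. Suppose that the induced map $\tilde N\to H^0FV$ factors through $V'$, and that $N\to H^0GV'$ factors through $V$. Then $V$ is good, and $\tilde V=V'$ as quotients of $\tilde N$. The kernels of the two surjections are good and correspond to each other.*

*Proof.* By (3.1) and Lemma 2.5, the factorizations give morphisms $f:V'\to FV$ and $g:V\to GV'$. The composite $G(f)g:V\to V$ is a module map commuting with the surjection from $N$, so it is the identity. In the same way $F(g)f$ is the identity. Thus $f$ is an isomorphism. The last assertion follows from the long exact sequence. ∎

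**Theorem 3.8.** *The functor $F$ restricts to an exact equivalence*
$$\mathrm{Hyp}_\tau(\Lambda)\simeq\mathrm{Hyp}_{\tilde\tau}(\Lambda^\vee).$$
*It acts on delta modules and mutations as in Propositions 3.4 and 3.5, and it commutes with $N\mapsto N^{\mathbf v}$.*

*Proof.* Let $f$ be a map of good modules. Apply Lemma 3.7 to the cokernels of $f$ and $\tilde f$. It shows that the cokernel and the image of $f$ are good and are preserved by the transform. The long exact sequence then gives the same for the kernel.

Now suppose that $N$ is good and that $N^{\mathbf v}$ exists. Put $V=N/N^{\mathbf v}$, and let $V'$ be the image of $\tilde N\to H^0FV$. By Lemma 3.6, $V'$ is $\mathbf v$-torsion. For any $\mathbf v$-torsion quotient $V''$ of $\tilde N$, the module $H^0GV''$ is $\mathbf v$-torsion, so $N\to GV''$ factors through $V$.

Taking $V''=V'$ verifies the hypotheses of Lemma 3.7. Applying $F$ to the factorization for a general $V''$ shows that $V''$ is a quotient of $V'$. Thus $\tilde N^{\mathbf v}$ exists and is the transform of $N^{\mathbf v}$.

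The same arguments apply to $G$. So $F$ and $G$ match the generators and the operations of Definition 2.4. ∎

### 3.3 Comparing two parameters

Call $\tau$ *admissible* if $\operatorname{Re}\tau>0$ and $\mathbf e(-1/\tau)$ is transcendental.

**Corollary 3.9.** *If $\tau_1,\tau_2$ are admissible, there is an exact equivalence*
$$\Theta:\mathrm{Hyp}_{\tau_1}(\Lambda)\to\mathrm{Hyp}_{\tau_2}(\Lambda),$$
*semilinear over an automorphism of $\mathbb C$. It takes each delta module to the one with the same data. Up to isomorphism, it commutes with $\mu_*$ for each mutation datum and with $N\mapsto N^{\mathbf v}$.*

*Proof.* For $i=1,2$, the field $\overline{\mathbb Q}(\mathbf e(r\tilde\tau_i):r\in\mathbb Q)$ is the fraction field of the group algebra of $\mathbb Q$ over $\overline{\mathbb Q}$. The resulting isomorphism of countable fields extends to an automorphism of $\mathbb C$. Transport of structure identifies $\mathrm{Hyp}_{\tilde\tau_1}(\Lambda^\vee)$ with $\mathrm{Hyp}_{\tilde\tau_2}(\Lambda^\vee)$ and preserves all data. Compose with Theorem 3.8 on both sides. The rules for dualizing data do not involve $\tau$. ∎

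**Lemma 3.10.** *Every $A\in\mathbb C^\times$ that is not a root of unity equals $\mathbf e(\tau)$ for an admissible $\tau$.*

*Proof.* Choose $\tau$ with $\mathbf e(\tau)=A$ and $\operatorname{Re}\tau>0$. It is not rational. If it is algebraic, then it is admissible by the Gelfond–Schneider theorem.

Otherwise the numbers $y_k=-1/(\tau+k)$, $k=0,1,2$, are linearly independent over $\mathbb Q$. So are $2\pi i$ and $2\pi i\tau$. The six exponentials theorem [Lan66] says that one of the six numbers $\mathbf e(y_k)$, $\mathbf e(\tau y_k)$ is then transcendental. Since $\mathbf e(\tau y_k)=\mathbf e(y_k)^{-k}$, some $\tau+k$ is admissible. ∎

## 4 Skein theory of a punctured Heegaard surface

### 4.1 The marked skein algebra

Choose a Heegaard splitting of $M$ of genus $g\ge1$. Let $\Sigma$ be the Heegaard surface minus an open disk, with two marked points $p,p'$ on its boundary. Obtain $Y_1$ from $\Sigma\times I$ by attaching 2-handles below along one cut system, and $Y_2$ by attaching them above along the other. Attaching both gives $Y=M-\mathbb B$.

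For each of these manifolds, let $\mathfrak S(-)$ be the span of framed tangles ending on the two intervals $\{p,p'\}\times I$. We impose the Kauffman relations, and we set to zero any tangle with a trivial arc returning to one interval. These spaces are graded by the number of arcs.

The algebra $\mathfrak S=\mathfrak S(\Sigma\times I)$ has the following properties. They are due to Muller [Mul16]; see [LP19] for specialized coefficients.

**(M1)** Simple multicurves form a basis, and noncrossing ones commute up to a power of $A$. For noncrossing arcs, $xy=A^{\omega(x,y)}yx$. To compute $\omega$, order the ends at each marked point using the orientation. An end of $x$ and an end of $y$ at the same point contribute $1$ if the end of $x$ comes first, and $-1$ otherwise.

**(M2)** Let $x$ be a simple arc and $y$ a simple multicurve. For large $k$, both $x^ky$ and $yx^k$ are combinations of simple multicurves not crossing $x$. These also avoid every arc that crosses neither $x$ nor $y$.

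**(M3)** Inverting the arcs of a triangulation $\Delta$ gives a localization of $\mathfrak S$, namely the quantum torus on $(\mathbb Z^\Delta,\omega)$. We write $[u]$ for its normalized monomials, so that $[u][u']=A^{\omega(u,u')/2}[uu']$.

**(M4)** Any two triangulations are related by flips. If $x$ is a diagonal of a quadrilateral with consecutive sides $e_1,\dots,e_4$, the other diagonal is
$$x'=[e_1e_3/x]+[e_2e_4/x].$$
The monomial $e_2e_4/e_1e_3$ pairs to $\pm4$ with $x$ and to zero with the other arcs of $\Delta$.

Call the boundary arcs $s_0$ and $s_{2g}$. Their product $c$ is central. Let $\mathcal A$, $\mathcal M_1$ and $\mathcal M_2$ be the degree zero parts of $\mathfrak S[c^{-1}]$, $\mathfrak S(Y_1)[c^{-1}]$ and $\mathfrak S(Y_2)[c^{-1}]$. Then $\mathcal M_1$ is a left $\mathcal A$-module and $\mathcal M_2$ is a right $\mathcal A$-module. Each is generated by the empty tangle $\emptyset$.

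**Lemma 4.1.** $\mathcal M_2\otimes_{\mathcal A}\mathcal M_1\cong\mathrm{Sk}_A(M)$.

*Proof.* By general position, attaching a 2-handle imposes exactly the handle slide relations [Prz99]. Hence $\mathfrak S(Y)=\mathfrak S(Y_2)\otimes_{\mathfrak S}\mathfrak S(Y_1)$. Since $s_0$ becomes a unit of degree one, the left side of the lemma is the degree zero part of $\mathfrak S(Y)[c^{-1}]$.

The part of $\mathfrak S(Y)$ with $k$ and $k'$ endpoints on the two intervals is the relative skein module with boundary object $V_k\otimes V_{k'}$. Here $V_k$ denotes the Jones–Wenzl object. Decompose this tensor product into objects $V_l$.

The relative skein module with boundary object $V_l$ is zero for $l>0$. Indeed, a circle around the endpoint acts by $-A^{2l+2}-A^{-2l-2}$. After sliding it over the sphere $\partial Y$, it acts by the different scalar $-A^2-A^{-2}$.

Therefore $\mathfrak S(Y)=\mathrm{Sk}_A(M)\otimes\mathbb C[s_0]$. Sliding $s_{2g}$ over $\partial Y$ shows that $c$ acts as $s_0^2$. ∎

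In particular $\mathcal M_1\ne0$, because $Y_1$ also occurs in a splitting of $S^3$. We will study the whole complex $\mathcal M_2\otimes^{\mathbb L}_{\mathcal A}\mathcal M_1$.

### 4.2 A triangulation adapted to a handlebody

In the annulus $(\mathbb R/2\mathbb Z)\times[0,1]$, mark the points $L_i=(i,0)$ and $R_i=(i,1)$. Triangulate it by the segments
$$x_1=L_0R_0,\quad x_2=R_0L_1,\quad x_3=L_1R_1,\quad x_4=R_1L_2,$$
$$y_1=L_0L_1,\quad y_2=R_0R_1,\quad y_3=L_1L_2,\quad y_4=R_1R_2.$$
Take $g$ copies. In the $i$-th copy put $y_1=s_{2i-2}$, $y_2=y_3=s_{2i-1}$ and $y_4=s_{2i}$. Glue arcs with the same name to obtain an oriented surface. We can identify it with $\Sigma$ so that the cores of the annuli are the attaching curves of $Y_1$. This gives a triangulation $\Delta_1$.

We work in one annulus and suppress $i$. Write $s_-,s,s_+$ for its three arcs $s_l$. Indices $j$ are taken modulo 4, and $\epsilon=(-1)^j$. We orient the model so that the ends occur in the order
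$$\text{at }p:\ s_-,x_1,x_4,s,x_3,x_4,s_+;\qquad \text{at }p':\ s_+,x_1,x_2,s,x_3,x_2,s_-.$$
In particular the $s_l$ commute with each other. Put
$$k=s/s_-,\qquad k'=s_+/s,\qquad m=[x_1x_3/x_2x_4],$$
$$d_j=[y_{j-1}y_j/x_{j-1}x_{j+1}],\qquad v_j=[x_{j-1}x_{j+1}/x_j].$$
Rule (M1) gives the following values of $\omega(\text{row},\text{column})$.

| | $x_1$ | $x_2$ | $x_3$ | $x_4$ |
|---|---|---|---|---|
| $k$ | $-2$ | $2$ | $2$ | $-2$ |
| $k'$ | $2$ | $2$ | $-2$ | $-2$ |
| $m$ | $2$ | $2$ | $2$ | $2$ |
| $d_2$ | $0$ | $-4$ | $0$ | $0$ |

These four monomials pair to zero with all other arcs of $\Delta_1$. Also $d_1=[d_2k'm]$, $d_3=[d_2km]$ and $d_4=d_2kk'$. If $x_j'$ is the flip of $x_j$, then (M4) and the table give
$$x_j'=v_j(1+A^{2\epsilon}d_j),\qquad x_{j+2}=A^{-\epsilon}v_jm^{-\epsilon}. \tag{4.1}$$

Let $\mathfrak S'$ be obtained from $\mathfrak S$ by inverting all the $s_l$. It is a localization, by (M1) and (M2). Its degree zero part is $\mathcal D=\mathcal A[\sigma_l^{-1}]$, where $\sigma_l=s_l/s_0$.

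**Lemma 4.2.** *The algebra $\mathfrak S'$ is generated by the $s_l^{\pm1}$ and by the arcs $x_j,x_j'$ of all the annuli.*

*Proof.* This is a version of Muller's covering argument. Let $V$ be the quotient of $\mathfrak S'$ by the subalgebra that these elements generate, viewed as a left module over that subalgebra. Suppose $V\ne0$. Choose $0\ne y\in V$ for which the set of arcs $x_j$ killing $y$ is maximal.

In each annulus select either $\{x_1,x_3\}$ or $\{x_2,x_4\}$. The selected arcs and the $s_l$ cut $\Sigma$ into quadrilaterals whose diagonals are among the generators. By (M2), some product of selected arcs kills $y$. Apply its factors one at a time and stop at the last nonzero vector. This vector is killed by a selected arc, and by every arc killing $y$. By maximality, a selected arc kills $y$.

This holds for every selection. So in some annulus $y$ is killed by both $x_j$ and $x_{j+1}$. But $x_j'x_j$ is a multiple of $x_{j-1}x_{j+1}$ plus a unit. Hence $y=0$, a contradiction. ∎

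**Lemma 4.3.** *In $\mathfrak S(Y_1)$ we have*
$$s_l\emptyset=s_0\emptyset,\qquad x_j'\emptyset=-A^{3\epsilon}x_{j+2}\emptyset.$$
*The $\sigma_l$ act bijectively on $\mathcal M_1$, so $\mathcal M_1$ is a $\mathcal D$-module.*

*Proof.* Compressing the cores turns each annulus into two bigons. This gives the first relation.

The arc $x_j'$ is obtained from $x_{j+2}$ by one Dehn twist about the core, in a direction that alternates with $j$. In $Y_1$ this twist only changes the framing by one. Thus $x_j'\emptyset=\kappa^\epsilon x_{j+2}\emptyset$, with $\kappa=-A^{\pm3}$. Multiplying by $x_j$, for $j=2$ and $j=1$, gives
$$(A^{-1}[x_1x_3]+As_0^2-\kappa[x_2x_4])\emptyset=0,$$
$$(A^2[x_2x_4]+s_0^2-\kappa^{-1}A[x_1x_3])\emptyset=0.$$
If $\kappa=-A^{-3}$, these imply $(A^6-1)s_0^2\emptyset=0$, which contradicts $\mathcal M_1\ne0$. So $\kappa=-A^3$, and in that case the two equations agree.

Finally, $a\emptyset=a\sigma_l^N\emptyset$ for $a\in\mathcal A$. By (M1) and (M2), for large $N$ this is a sum of eigenvectors of $\sigma_l$ with nonzero eigenvalues. ∎

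### 4.3 The Weyl algebra of a handlebody

For each annulus, adjoin invertible variables $t,w$ with $wt=A^4tw$. They commute with $\mathfrak S$ and with the variables of the other annuli. Denote the enlarged algebras by $\mathcal A^+$ and $\mathcal D^+$, and their common skew field by $\mathbb F$. Let $\mathbf t$ and $\mathbf w$ be the products of all the $t$ and of all the $w$. Put
$$\mathcal M_1^+=\mathcal M_1\otimes\mathbb C[t_1^{\pm1},\dots,t_g^{\pm1}],$$
where every $w$ fixes $1$.

For a triangulation $\Delta$, let $\mathcal T_\Delta\subset\mathbb F$ be the degree zero part of its quantum torus, enlarged in the same way. Define
$$\xi_1=ts_0^{-1}x_1,\qquad \xi_2=ts_0^{-1}x_2,\qquad \xi_3=s_0^{-1}x_3,\qquad \xi_4=s_0^{-1}x_4.$$
The monomials $\xi_j,k,k',w,d_2$ of all the annuli give a basis of the lattice $\Lambda$ of $\mathcal T_{\Delta_1}$. The monomials $k,k',w,d_2$ commute with each other. By the table, they pair nondegenerately with the $\xi_j$. So $\omega$ is nondegenerate on $\Lambda$.

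Put $H=w/k'$ and $Z=Hm^{-1}$. Then $\omega(Z,d_2)=4$, and $Z$ commutes with every other basis monomial. Let $\nu$ be the product, over the annuli, of the commuting mutations $d_2\mapsto(1+A^2Z)^{-1}d_2$. Define
$$z_2=-A^2\nu(d_2),\qquad z_4=z_2kk',\qquad z_1=z_2w,\qquad z_3=z_2wk/k'.$$
The table shows that $z_j\xi_j=A^{-4\epsilon}\xi_jz_j$, and that $z_j$ commutes with all the other $\xi$'s. Since $d_1=A^2Z^{-1}d_2w$, we have
$$-A^{2\epsilon}d_j=(1+A^{2\epsilon}Z^\epsilon)z_j \tag{4.2}$$
for all four values of $j$. Substituting into (4.1) gives
$$x_j'=v_j(1-z_j)-A^{3\epsilon}x_{j+2}H^\epsilon z_j. \tag{4.3}$$

**Definition 4.4.** Let $C_1$ be the Laurent polynomial algebra on the elements $k,k',w,z_2$ of all the annuli. Let $\mathcal B_1\subset\nu(\mathcal T_{\Delta_1})$ be generated by $C_1$, the $\xi_j$, and the elements
$$\partial_j=\xi_j^{-1}(1-z_j).$$
Let $\mathcal O_1$ be the left $\mathcal B_1$-module generated by a vector $1$, subject to the relations that $k,k',w,z_2$ fix it and the $\partial_j$ kill it.

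The vectors $\xi^a1$, $a\in\mathbb N^{4g}$, span $\mathcal O_1$. They form a basis, since $\mathcal O_1$ maps to the delta module induced from the same character of $C_1$. They have distinct $C_1$-weights, and $\partial_j$ lowers any positive exponent $a_j$ with a nonzero coefficient. So $\mathcal O_1$ is simple.

**Proposition 4.5.** *Put $\mathcal A_1=\mathcal A^+\cap\mathcal B_1$.*

1. *Each $t$ lies in $\mathcal B_1$. For $a\in\mathcal A^+$, both $\mathbf t^Na$ and $a\mathbf t^N$ lie in $\mathcal B_1$ for large $N$.*
2. *The algebra $\mathcal B_1$ is a localization of $\mathcal A_1$, with denominators that are monomials of $C_1$.*
3. *There is an isomorphism $\mathcal A^+\otimes_{\mathcal A_1}\mathcal O_1\cong\mathcal M_1^+$.*

*Proof.* (1) Up to a monomial in $k,k'$ from the various annuli, $d_2\doteq t(\xi_1\xi_3)^{-1}$. Also $\xi_1\xi_3Z\doteq\xi_2\xi_4H$. So (4.2) for $j=2$ gives
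$$t\,z_2^{-1}=h\,\xi_1\xi_3+h'\,\xi_2\xi_4, \tag{4.4}$$
where $h,h'$ are nonzero scalars times monomials in the $k,k',w$. Hence $t\in\mathcal B_1$.

By (4.3), the elements $s_0^{-1}x_j$ and $s_0^{-1}x_j'$ lie in $\mathcal B_1$ after multiplication by a power of $t$. By Lemma 4.2, they generate $\mathcal D^+$ together with $\sigma_l^{\pm1},t^{\pm1},w^{\pm1}$. All these generators commute with $\mathbf t$ up to scalars. This proves (1).

(2) By (4.4), every $z_j^{-1}$ lies in $\mathcal D^+$, and
$$z_2^{-1}\in\mathcal D^+\xi_j+\mathcal D^+\xi_{j-1}\xi_{j+1}.$$
The element $\xi_j\partial_jz_j^{-1}$ lies in $\mathcal D^+$ by the definition of $\partial_j$. So does $\xi_{j-1}\xi_{j+1}\partial_jz_j^{-1}$, by (4.3). Therefore $z_2^{-1}\partial_jz_j^{-1}\in\mathcal D^+$.

The generators of $\mathcal B_1$ commute with monomials of $C_1$ up to scalars. So any element of $\mathcal B_1$ can be moved into $\mathcal D^+$ by multiplying it, on either side, by a product of the $z_2^{-1}$. Further multiplication by powers of the $\sigma_l$ puts both the product and the multiplier in $\mathcal A^+$.

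(3) Put $\mathcal N=\mathcal A^+\otimes_{\mathcal A_1}\mathcal O_1$. The module $\mathcal O_1$ is free of rank one over the domain generated by the $\xi_j$. Each $t$ commutes with the $\xi_j$, and $t\cdot1\ne0$ by (4.4). Hence $t$ is injective on $\mathcal O_1$, and $\mathcal N=\bigcup_N\mathbf t^{-N}\mathcal O_1$. The $\sigma_l$ act bijectively on $\mathcal N$, so it is a $\mathcal D^+$-module.

The module $\mathcal N$ is simple. Indeed, a nonzero submodule meets $\mathcal O_1$ in a nonzero $\mathcal A_1$-submodule. The denominators in (2) act diagonally with nonzero eigenvalues, so this intersection is a $\mathcal B_1$-submodule. It is therefore all of $\mathcal O_1$.

Let $\mathcal P$ be the cyclic $\mathcal D^+$-module with relations
$$\sigma_l1=1,\qquad w1=1,\qquad s_0^{-1}(x_j'+A^{3\epsilon}x_{j+2})1=0.$$
It surjects onto $\mathcal M_1^+$ by Lemma 4.3, and onto $\mathcal N$ by (4.3).

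We claim that the vectors $t^e\xi^a1$, with $e\in\mathbb Z^g$ and $a\in\mathbb N^{4g}$, span $\mathcal P$. By Lemma 4.2 it suffices to check that their span is stable under $s_0^{-1}x_j'$. If $a_j>0$, use the exchange relation for $x_j'x_j$. If $a_j=0$, commute $x_j'$ to the right and use the last defining relation.

Multiplying that relation by $s_0^{-1}x_j$ also expresses $t\cdot1$ through $\xi_1\xi_31$ and $\xi_2\xi_41$. Thus each element of $\mathcal P$, multiplied by a power of $\mathbf t$, is a combination of the $\xi^a1$. These vectors are independent in $\mathcal N$. So $\mathcal P\cong\mathcal N$ is simple, and its surjection onto $\mathcal M_1^+\ne0$ is an isomorphism. ∎

Reflection in $I$ is an anti-isomorphism that replaces $A$ by $A^{-1}$. Using it, apply the same construction to $Y_2$, with $(w,t^{-1})$ in place of $(t,w)$. We obtain a triangulation $\Delta_2$, algebras $C_2\subset\mathcal B_2$ and $\mathcal A_2=\mathcal A^+\cap\mathcal B_2$, and a right module $\mathcal O_2$. They satisfy
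$$\mathcal O_2\otimes_{\mathcal A_2}\mathcal A^+\cong\mathcal M_2^+=\mathcal M_2\otimes\mathbb C[w_1^{\pm1},\dots,w_g^{\pm1}],$$
where now every $t$ fixes $1$. Note that $\mathbf w$ is a unit of $\mathcal B_1$ and $\mathbf t$ is a unit of $\mathcal B_2$.

## 5 A hypergeometric formula and results

### 5.1 The gluing bimodule

Put $R=\mathcal A_1\cap\mathcal A_2$. By Proposition 4.5(1) and its mirror image,
$$\mathcal A_1=R[\mathbf w^{-1}],\qquad \mathcal A_2=R[\mathbf t^{-1}],\qquad \mathcal A_2\mathcal A_1=\mathcal A^+.$$
Hence $\mathcal A^+$, $\mathcal B_1$ and $\mathcal B_2$ are localizations of $R$.

Let $\mathcal B=\mathcal B_2\otimes\mathcal B_1^{\mathrm{op}}$. Then $K=\mathcal B_2\mathcal B_1\subset\mathbb F$ is a left $\mathcal B$-module, and $\mathcal O=\mathcal O_2\otimes\mathcal O_1$ is a right $\mathcal B$-module.

**Proposition 5.1.** $\mathcal M_2\otimes^{\mathbb L}_{\mathcal A}\mathcal M_1\simeq\mathcal O\otimes^{\mathbb L}_{\mathcal B}K$.

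*Proof.* We have $K=\mathcal B_2\otimes_R^{\mathbb L}\mathcal B_1$ and $\mathcal A^+=\mathcal A_2\otimes^{\mathbb L}_R\mathcal A_1$. Therefore
$$\mathcal O\otimes^{\mathbb L}_{\mathcal B}K\simeq\mathcal O_2\otimes^{\mathbb L}_R\mathcal O_1\simeq\mathcal O_2\otimes^{\mathbb L}_{\mathcal A_2}\mathcal A^+\otimes^{\mathbb L}_{\mathcal A_1}\mathcal O_1\simeq\mathcal M_2^+\otimes^{\mathbb L}_{\mathcal A^+}\mathcal M_1^+.$$
Each auxiliary pair $(t,w)$ contributes the factor $\mathbb C\otimes^{\mathbb L}_{\mathbb C[t^{\pm1}]}\mathbb C[t^{\pm1}]=\mathbb C$. ∎

Put $C=C_2\otimes C_1$ and $r=8g$. Renumber the generators of $\mathcal B$ as $\xi_j,\partial_j$ with $1\le j\le r$. With the multiplication of $\mathcal B$, they satisfy
$$\partial_j=(1-z_j)\xi_j^{-1},\qquad z_j\xi_j=Q_j\xi_jz_j,\qquad Q_j=A^{\pm4}.$$
For $J\subset[r]=\{1,\dots,r\}$, let $\mathbb T_J$ be obtained from $\mathcal B$ by inverting $\partial_j$ for $j\in J$ and $\xi_j$ for $j\notin J$. Write $\mathbb T=\mathbb T_\varnothing$. Then $\mathbb T_J=\mu_J(\mathbb T)$, where $\mu_J$ is the product of the commuting mutations
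$$\xi_j\longmapsto\partial_j^{-1}=\xi_j(1-z_j)^{-1},\qquad j\in J.$$

By a *chart* we mean one of the following subalgebras of $\mathbb F$: a torus $\mathcal T_\Delta$, or a torus obtained from $\mathcal B_1$ or $\mathcal B_2$ by inverting one element of each pair $\xi_j,\partial_j$. Every chart is a localization of $R$.

By (M4) and Section 4.3, each chart is reached from $\mathcal T_{\Delta_1}$ through a finite sequence of charts. Each step is a flip or a product of mutations along pairwise orthogonal vectors. We fix such sequences. They identify the charts with $\mathcal T_\tau(\Lambda)$, and **their mutation data do not depend on $\tau$**.

A pair of charts thus makes $\mathbb F$ a module over $\mathcal T_\tau(\Lambda\oplus\bar\Lambda)$, where $\bar\Lambda=(\Lambda,-\omega)$.

**Lemma 5.2.** *For charts $\mathcal U$ and $\mathcal V$, the product $\mathcal U\mathcal V$ is the smallest nonzero $(\mathcal U,\mathcal V)$-subbimodule of $\mathbb F$.*

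*Proof.* Let $N$ be a nonzero subbimodule. Then $\mathfrak a=N\cap\mathcal V$ is a nonzero right ideal of $\mathcal V$, stable under left multiplication by $R$. If $s\in R$ is a unit of $\mathcal V$, the chain $\mathfrak a\subset s^{-1}\mathfrak a\subset s^{-2}\mathfrak a\subset\cdots$ stabilizes. Hence $s^{-1}\mathfrak a=\mathfrak a$. So $\mathfrak a$ is a two-sided ideal of the simple ring $\mathcal V$, and $1\in N$. ∎

Define $\mathbb T$-submodules of $\mathbb F$ by $N_J=\mathbb T\,\mathbb T_JK$.

**Proposition 5.3.** *Each $N_J$ is obtained from a delta module by finitely many operations $\mu_*$ and $(-)^{\mathbf v}$, with data independent of $\tau$. Every $\mathbb T$-homomorphism $N_J\to\mathbb F$ is a scalar multiple of the inclusion.*

*Proof.* The bimodule $\mathcal T_{\Delta_1}$ is the delta module of the sublattice $\{(u,-u)\}$ with trivial character.

Suppose that $\mathcal U'$ is obtained from $\mathcal U$ by one step, along a set of vectors $\mathbf v$. The module $\mathbb F$ has no $\mathbf v$-torsion. So applying the corresponding functors $\mu_*$ to $\mathcal U\mathcal V$ gives $\mathcal U'\mathcal U\mathcal V$. The quotient of this module by $\mathcal U'\mathcal V$ is $\mathbf v$-torsion. Any submodule with $\mathbf v$-torsion quotient is nonzero, so it contains $\mathcal U'\mathcal V$ by Lemma 5.2. Thus
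$$\mathcal U'\mathcal V=(\mathcal U'\mathcal U\mathcal V)^{\mathbf v}.$$
The same argument changes the right-hand chart. This constructs $\mathbb T_JK$, which is a product of two charts. Applying the functors attached to $\mu_J^{-1}$ gives $N_J$.

By Lemma 5.2, $N_\varnothing$ is the unique simple $\mathbb T$-submodule of $\mathbb F$, so a homomorphism $f:N_J\to\mathbb F$ preserves it. A small simple module over a $\mathbb C$-algebra has only scalar endomorphisms. Hence $f-\lambda$ kills $N_\varnothing$ for some $\lambda\in\mathbb C$. Finally, $N_J/N_\varnothing$ is torsion along the vectors of $\mu_J$, while $\mathbb F$ has no such torsion. So $f=\lambda$. ∎

### 5.2 The formula

The $N_J$ increase with $J$. Let $N^\bullet$ be the complex with $N^l=\bigoplus_{|J|=l}N_J$ whose differential is the alternating sum of the inclusions.

Let $\chi$ be the character of $C$ on the generator of $\mathcal O$. Put $\boldsymbol\xi=\xi_1\cdots\xi_r$ and $\chi'(f)=\chi(\boldsymbol\xi^{-1}f\boldsymbol\xi)$, so that $\chi'(z_j)=Q_j$. Let $\delta'$ be the $\mathbb T$-module induced from $\chi'$. It is a delta module whose data are independent of $\tau$.

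**Theorem 5.4.** *For every $i$,*
$$\mathrm{Tor}_i^{\mathcal A}(\mathcal M_2,\mathcal M_1)\cong\mathrm{Hom}_{\mathbb T}\big(\delta',H^{r-i}(N^\bullet)\big).$$

*Proof.* The argument is a $q$-analogue of the computation of local cohomology by Kashiwara's lemma. Put
$$p_{j,a}=\prod_{l=1}^a(1-Q_j^{-l}z_j)\quad(a>0),\qquad p_{j,a}=1\quad(a\le0).$$
Then $\xi_j^a=p_{j,a}\partial_j^{-a}$ for $a\ge0$. The algebra $\mathcal B_J=\mathcal B[\partial_j^{-1}:j\in J]$ therefore decomposes as
$$\mathcal B_J=\bigoplus_{a\in\mathbb Z^r}C\prod_{j\notin J}p_{j,a_j}\;\partial^{-a}.$$
In degree $a$, the Čech complex of the $\mathcal B_J$ is the Koszul complex of $p_{1,a_1},\dots,p_{r,a_r}$ on $C$. The algebra $C$ is finite étale over $\mathbb C[z_1^{\pm1},\dots,z_r^{\pm1}]$. So this Čech complex is a resolution, by bimodules that are flat on the right, of
$$D=\bigoplus_{a_1,\dots,a_r\ge1}C/(p_{1,a_1},\dots,p_{r,a_r})\;\partial^{-a}.$$
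The $p_{j,a}$ have simple roots, so $C$ acts semisimply on the left of $D$.

The weight space $D_{\chi'}$ has one basis vector $e_a$ for each $a$ with positive entries. The vector $e_{(1,\dots,1)}$ has right weight $\chi$ and is killed on the right by every $\partial_j$. Moreover
$$e_a\xi_j\doteq(1-Q_j^{-a_j})\,e_{a+1_j}\ne0,$$
where $1_j$ is the $j$-th unit vector. Thus $D_{\chi'}\cong\mathcal O$ as right $\mathcal B$-modules. It follows that $V=\mathrm{Tor}_i^{\mathcal B}(D,K)$ is a weight module with $V_{\chi'}=\mathrm{Tor}_i^{\mathcal B}(\mathcal O,K)$.

We have $N_J=\mathbb T\otimes_{\mathcal B}\mathcal B_J\otimes_{\mathcal B}K$. Since localization is exact, $H^{r-i}(N^\bullet)=\mathbb T\otimes_{\mathcal B}V$.

On a weight space where $z_j=Q_j^l$ with $l\ge1$, the map $\xi_j$ is a bijection onto the next weight space, with inverse $(1-Q_j^l)^{-1}\partial_j$. So inverting the $\xi_j$ does not change $V_{\chi'}$. The functor $\mathrm{Hom}_{\mathbb T}(\delta',-)$ takes this weight space, and Proposition 5.1 completes the proof. ∎

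### 5.3 Independence of the parameter

**Theorem 5.5.** *Let $M$ be a closed connected oriented 3-manifold with a Heegaard splitting of positive genus. For each $i$, the dimension of $\mathrm{Tor}_i^{\mathcal A}(\mathcal M_2,\mathcal M_1)$ is the same for all $A\in\mathbb C^\times$ that are not roots of unity. In particular, for all such $A$,*
$$\dim_{\mathbb C}\mathrm{Sk}_A(M)=d(M).$$

*Proof.* By Lemma 3.10, write two such parameters as $\mathbf e(\tau_1)$ and $\mathbf e(\tau_2)$ with $\tau_1,\tau_2$ admissible. Let $\Theta$ be the equivalence of Corollary 3.9 for the lattice $\Lambda\oplus\bar\Lambda$. By Proposition 5.3, the $N_J$ are hypergeometric, and
$$\Theta N_J(\tau_1)\cong N_J(\tau_2),\qquad \Theta\delta'(\tau_1)\cong\delta'(\tau_2).$$

Fix such an isomorphism for $J=[r]$. It takes the submodule $\Theta N_J(\tau_1)$ to a submodule of $N_{[r]}(\tau_2)$ isomorphic to $N_J(\tau_2)$. By the second part of Proposition 5.3, this submodule equals $N_J(\tau_2)$. Hence $\Theta N^\bullet(\tau_1)\cong N^\bullet(\tau_2)$ as complexes.

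The functor $\Theta$ is exact and preserves dimensions of Hom spaces. So Theorem 5.4 gives the first assertion. For the second, take $i=0$, use Lemma 4.1, and let one of the two parameters be transcendental. ∎

**Corollary 5.6.** *Suppose that the skein module of $M$ over the Laurent polynomial ring $\mathbb Q[A^{\pm1}]$ is a direct sum of cyclic modules. Then each torsion element is killed by a product of cyclotomic polynomials.*

*Proof.* There are $d(M)$ free summands. A summand $\mathbb Q[A^{\pm1}]/(f)$ with $f\ne0$ makes the dimension exceed $d(M)$ at every nonzero root of $f$. By Theorem 5.5, these roots are roots of unity. ∎

The hypothesis holds whenever the skein module is finitely generated, and more generally whenever it is tame in the sense of [DKS25].

## References

- [Bai26] C.-Y. Bai, *Derived skein module*, arXiv:2606.11122.
- [Bel26] G. Belletti, *Dimension bounds on skein modules*, arXiv:2611.40393.
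- [Bro00] C. J. B. Brookes, *Crossed products and finitely presented groups*, J. Group Theory 3 (2000).
- [DKS25] R. Detcherry, E. Kalfagianni, A. Sikora, *Kauffman bracket skein modules of small 3-manifolds*, Adv. Math. 467 (2025).
- [DNV21] A. Debrouwere, L. Neyt, J. Vindas, *The nuclearity of Gelfand–Shilov spaces and kernel theorems*, Collect. Math. 72 (2021).
- [Fad95] L. Faddeev, *Discrete Heisenberg–Weyl group and modular group*, Lett. Math. Phys. 34 (1995).
- [FG09] V. Fock, A. Goncharov, *The quantum dilogarithm and representations of quantum cluster varieties*, Invent. Math. 175 (2009).
- [FKV01] L. Faddeev, R. Kashaev, A. Volkov, *Strongly coupled quantum discrete Liouville theory I*, Comm. Math. Phys. 219 (2001).
- [GJS23] S. Gunningham, D. Jordan, P. Safronov, *The finiteness conjecture for skein modules*, Invent. Math. 232 (2023).
- [Gro55] A. Grothendieck, *Produits tensoriels topologiques et espaces nucléaires*, Mem. Amer. Math. Soc. 16 (1955).
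- [GW22] S. Garoufalidis, C. Wheeler, *Modular $q$-holonomic modules*, arXiv:2203.17029.
- [Lan66] S. Lang, *Introduction to Transcendental Numbers*, Addison-Wesley, 1966.
- [LP19] T. T. Q. Lê, J. Paprocki, *On Kauffman bracket skein modules of marked 3-manifolds and the Chebyshev–Frobenius homomorphism*, Algebr. Geom. Topol. 19 (2019).
- [MP88] J. C. McConnell, J. J. Pettit, *Crossed products and multiplicative analogues of Weyl algebras*, J. London Math. Soc. 38 (1988).
- [Mul16] G. Muller, *Skein and cluster algebras of marked surfaces*, Quantum Topol. 7 (2016).
- [Prz99] J. Przytycki, *Fundamentals of Kauffman bracket skein modules*, Kobe J. Math. 16 (1999).
- [Rie88] M. Rieffel, *Projective modules over higher-dimensional noncommutative tori*, Canad. J. Math. 40 (1988).
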